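# Non-uniqueness of bounded weak solutions to the unforced SQG equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Resnick's global weak solutions of the inviscid surface quasi-geostrophic equation are not unique. No external force is used. The solutions are bounded, integrable, conserve the Hamiltonian, and are vanishing viscosity limits. The datum is radial and compactly supported, and it lies in $C^\gamma\cap H^s$ for all $\gamma<1$ and $s<2$. Its regularity is optimal: a bound $\|\nabla\theta_0\|_{L^p}\le\Gamma(p)$ forces uniqueness for radial data if and only if $\int^\infty dp/\Gamma(p)=\infty$.

## 1. Introduction

Let $G=(-\Delta)^{-1/2}$ be convolution with $1/(2\pi|x|)$ on $\mathbb R^2$, and let $U=\nabla^\perp G$. The surface quasi-geostrophic equation is
$$\partial_t\theta+U\theta\cdot\nabla\theta=0,\qquad \theta(0)=\theta_0. \tag{SQG}$$
We write $\langle f,g\rangle=\int fg$, without complex conjugation, and $\|\cdot\|_p$ for the $L^p$ norm.

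Given $\theta_0\in L^1\cap L^\infty$, an *admissible solution* is a weakly continuous map $\theta:[0,\infty)\to L^2$ such that
$$\langle\theta(t),\psi\rangle=\langle\theta_0,\psi\rangle+\int_0^t\langle\theta,U\theta\cdot\nabla\psi\rangle\,dt',\qquad \|\theta(t)\|_p\le\|\theta_0\|_p$$
for all $t\ge0$, $\psi\in C_c^\infty$ and $1\le p\le\infty$.

### Previous results

Resnick [18] constructed global weak solutions for $L^2$ data in 1995, and Marchand [16] extended the theory to $L^p$, $p>4/3$. Uniqueness in Resnick's class has remained open. The strongest non-uniqueness results are of two kinds.

* **Without force, below $L^2$.** Buckmaster, Shkoller and Vicol [4] used convex integration to obtain non-unique solutions of negative regularity. Dai–Giri–Radu and Looi–Isett [9] reached every negative Hölder exponent. Bruè, Jin and Nguyen [3] reached $\theta\in L^p$ with $p$ slightly above $4/3$. These constructions violate conservation of the Hamiltonian $\langle\theta,G\theta\rangle$, which is impossible for $L^3$ solutions [14].
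* **With a force.** Castro, Faraco, Mengual and Solera [5] extended Vishik's theorem [20] to SQG in supercritical Sobolev spaces. Mengual and Solera [17] treated the dissipative equation.

To our knowledge, no example of non-uniqueness was known for the unforced equation in $L^\infty_tL^2_x$.

### New results

Let $\Gamma:[2,\infty)\to[1,\infty)$ be any nondecreasing function.

**Theorem 1.** *Suppose $\int_2^\infty dp/\Gamma(p)<\infty$. There is a radial, compactly supported $\theta_0$, smooth away from the origin and in $H^s$ for all $s<2$, such that*
$$\|\nabla\theta_0\|_p\le\Gamma(p)\qquad(2\le p<\infty) \tag{1}$$
*and (SQG) has a continuum of admissible solutions with datum $\theta_0$, besides the stationary one.*

*Each of these solutions is non-radial at a sequence of times tending to $0$ and conserves the Hamiltonian. Each is a weak limit of smooth solutions of $\partial_t\theta+U\theta\cdot\nabla\theta=\nu\Delta\theta$, with $\nu\to0$ and data converging to $\theta_0$ in $W^{1,p}$ for all $p<\infty$.*

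The hypothesis on $\Gamma$ cannot be weakened.

**Proposition 2.** *Suppose $\int_2^\infty dp/\Gamma(p)=\infty$. If $\theta_0$ is radial, compactly supported and satisfies (1), then the stationary solution is the only admissible solution.*

For example, $\Gamma(p)\sim p\log p$ gives uniqueness, while $p(\log p)^{1+\epsilon}$ does not. Proposition 2 is Yudovich's argument [21]; compare [1, 19]. We do not claim that the solutions of Theorem 1 remain continuous or conserve the $L^2$ norm.

### Method and credit

We start from the idea by which Han-Kwan and Hauray [12], following Grenier [10], disproved the quasineutral limit near unstable equilibria. An unstable equilibrium, rescaled to have growth rate $\sigma$, amplifies a perturbation of size $\kappa^m$ to a fixed size in time $O(\sigma^{-1}\log(1/\kappa))$. A polynomial loss therefore costs only a logarithm in time.

We use this at infinitely many scales. Each of a family of nested vortices perturbs the next larger one, with a polynomial loss, and the amplification times are summable.

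Such cascades were recently used for the two-dimensional Euler equation by Coiculescu [7], Choi [6], and Hou, Qin, Song and Zhang [13]. The concentric geometry and the final compactness step appear in [7]. The use of nearly equal consecutive growth rates, and the threshold $\int dp/\Gamma$, appear in [13]. Building unstable vortices from thin rings follows [5].

For Euler, bounded vorticity gives a well-posed flow with bounded velocity, so the vortices stay apart. For SQG, a vortex that has left the linear regime has no known regularity, velocity bound or support bound. There is also no Rayleigh ODE for the spectral problem. Our proof has three ingredients that address this.

1. We split the solution into passive scalars, one for each vortex, and allow them to overlap.
2. We control each scalar in a weighted $L^2$ norm, with no derivatives. The estimate closes by a low-regularity form of the Guo–Strauss bootstrap [2, 11].
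3. We construct by hand a three-ring vortex that has a simple dominant mode, nonzero couplings to smaller and larger scales, and no rotation at its centre.

## 2. Preliminaries

The components of $U$ are antisymmetric, and they are bounded on $L^p$ for $1<p<\infty$. The following fact underlies Resnick's theorem.

**Lemma 3.** *For $\psi\in C_c^\infty$ there is a compact operator $\mathcal C_\psi$ on $L^2$ with $\langle w,Uw\cdot\nabla\psi\rangle=\langle w,\mathcal C_\psi w\rangle$.*

*Proof.* Take $\mathcal C_\psi=\frac12\sum_i[\partial_i\psi,U_i]$. Its kernel is bounded by $C\min(|x-x'|^{-1},|x-x'|^{-2})$ and vanishes unless $x$ or $x'$ lies in $\operatorname{supp}\psi$. The part with $|x-x'|\le\epsilon$ has norm $O(\epsilon)$, and the rest is Hilbert–Schmidt. ∎

Every admissible solution conserves the Hamiltonian. Indeed, let $\Pi$ be the Fourier projection onto frequencies between $1/n$ and $n$. Since $\theta U\theta\in L^\infty_tL^2_x$, as $n\to\infty$ we have the bounded convergence
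$$\tfrac d{dt}\langle\Pi\theta,G\Pi\theta\rangle=2\langle\theta U\theta,\nabla G\Pi\theta\rangle\to2\langle\theta U\theta,\nabla G\theta\rangle=0 .$$

*Proof of Proposition 2.* Let $w=\theta-\theta_0$. By density we may test the equation with $\theta_0$. Using $\|\theta(t)\|_2\le\|\theta_0\|_2$ and $U\theta_0\cdot\nabla\theta_0=0$, we get for each small $\epsilon>0$
$$\|w(t)\|_2^2\le X(t):=\epsilon+2\int_0^t|\langle w,Uw\cdot\nabla\theta_0\rangle|\,dt'.$$
Hölder's inequality and the boundedness of $w$ give
$$X'\le C\Gamma(p)\|w\|_{2p/(p-1)}^2\le C\Gamma(p)X^{1-1/p},$$
with $C$ independent of $p\ge2$. Choose $p=\log(1/X)$ while $X\le e^{-2}$. Then
$$\int_{\max(2,\log(1/X(t)))}^{\log(1/\epsilon)}\frac{dp}{\Gamma(p)}\le Ct.$$
Hence $X(t)\to0$ as $\epsilon\to0$, and $w=0$. ∎

## 3. The vortex

Let $(r,\phi)$ be polar coordinates. "Even" means invariant under $x\mapsto-x$. For a radial $\Theta\in C_c^\infty$ that is constant near $0$, write
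$$U\Theta=\Omega(r)x^\perp,\qquad b=\Theta'/r .$$
Then $Uw\cdot\nabla\Theta=-b\,\partial_\phi Gw$. The transpose of the linearized operator $w\mapsto-U\Theta\cdot\nabla w-Uw\cdot\nabla\Theta$ is
$$\mathcal L\psi=\Omega\,\partial_\phi\psi-G(b\,\partial_\phi\psi).$$

The function $\Omega$ is smooth on $\mathbb R^2$, and it and its derivatives are $O(r^{-3})$. So the first term of $\mathcal L$ generates composition with $x\mapsto e^{it\Omega(|x|)}x$, which has norm $O((1+|t|)^m)$ on $H^m$. The second term is bounded on $H^m$. Thus $e^{t\mathcal L}$ is a group on every $H^m$, and it commutes with rotations.

**Proposition 4.** *There exist such a $\Theta$, with $\nabla\Theta$ supported in an annulus $\{2\le r\le R\}$, a number $\lambda$ with $\operatorname{Re}\lambda=1$, and functions*
$$h=h_0(r)e^{-2i\phi}\in\bigcap_mH^m,\qquad W=W_0(r)e^{2i\phi}\in C_c^\infty,$$
*with $W$ supported in that annulus, such that:*

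**(V1)** *$\Omega(0)=0$.*

**(V2)** *$\mathcal Lh=\lambda h$, $\langle W,h\rangle=1$, and*
$$\pi_0:=\langle W,r^2e^{-2i\phi}\rangle\ne0,\qquad \pi_1:=\langle bh,r^{-3}e^{2i\phi}\rangle\ne0.$$

**(V3)** *For every even $\psi\in C_c^\infty$ and all $t\ge0$,*
$$\big\|e^{t\mathcal L}\psi-e^{\lambda t}\langle W,\psi\rangle h-e^{\bar\lambda t}\langle\overline W,\psi\rangle\bar h\big\|_{H^4}\le C_\psi e^{t/2}.$$

*Proof.* **Step 1: angular modes.** Put $\tau=\log r$ and $\Theta'(r)=f(\tau)$. Define
$$\Phi_j(\tau)=\frac1{2\pi}\int_0^{2\pi}\frac{\cos j\phi\,d\phi}{\sqrt{2\cosh\tau-2\cos\phi}}=\sum_{l\ge0}n_l\,n_{l+|j|}\,e^{-(2l+|j|+1/2)|\tau|}. \tag{2}$$
Here $n_l=4^{-l}\binom{2l}l\le1$ are the Taylor coefficients of $(1-z)^{-1/2}$, so $n_1=\frac12$ and $n_2=\frac38$. As $\tau\to0$ we have $\Phi_j=O(|\log|\tau||)$ and, by dominated convergence,
$$e^{-3\tau/2}\Phi_1(\tau)-\Phi_2(\tau)\to\frac1{2\pi}\int_0^{2\pi}\sin\tfrac{3\phi}2\,d\phi=\frac2{3\pi}=:\mu. \tag{3}$$

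On the mode $e^{\pm ij\phi}$, the operator $G$ has kernel $(rr')^{-1/2}\Phi_j(\tau-\tau')$ with respect to $r'dr'$. Applying this to $\partial_1\Theta=\Theta'\cos\phi$ gives
$$\Omega(e^\tau)=\int e^{-3(\tau-\tau')/2}\Phi_1(\tau-\tau')f(\tau')\,d\tau',\qquad \Omega(0)=\tfrac12\int f .$$
On functions $\psi=r^{-1/2}\xi(\tau)e^{-ij\phi}$, the operator $\mathcal L$ acts as $\xi\mapsto-ijH_j\xi$, where
$$H_j\xi=\Omega\xi-\Phi_j*(f\xi).$$
We regard $H_j$ as a bounded operator on $\mathcal X=L^2(|f|\,d\tau)$. It is symmetric for the bilinear form $\int f\xi\tilde\xi$.

Fix $0\le\chi\in C_c^\infty(-1,1)$ with integral $1$. We take
$$f(\tau)=\sum_{i=1}^3\frac{\omega_i}\varepsilon\chi\Big(\frac{\tau-\tau_i}\varepsilon\Big),\qquad(\tau_i)=(-D,0,2D),\qquad(\omega_i)=(-A,1,A-1).$$
Then $\int f=0$, which is (V1). We shall choose $D$ large, $A=A(D)$, and then $\varepsilon$ small.

**Step 2: a matrix.** Let $\mathcal M$ be the real $3\times3$ matrix with entries $\mathcal M_{il}=-\Phi_2(\tau_i-\tau_l)\omega_l$ for $i\ne l$, and
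$$\mathcal M_{ii}=d_i:=\mu\omega_i+\sum_{l\ne i}e^{-3(\tau_i-\tau_l)/2}\Phi_1(\tau_i-\tau_l)\omega_l .$$
The $d_i$ are affine in $A$. By (2), as $D\to\infty$,
$$d_1\to(\tfrac12-\mu)A,\qquad d_2\to\mu+\tfrac12(A-1),\qquad d_3\to\mu(A-1).$$
So we can choose $A=A(D)$ such that $d_1=d_2=:d$. Then
$$A\to A_*=\tfrac{3\pi}4-1\in(1.3,1.4),\qquad d-d_3\to d_*=\mu+(\tfrac12-\mu)(A_*-1)>0.2 .$$

Put $\beta=\Phi_2(D)\sim\frac38e^{-5D/2}$. We have $\mathcal M_{12}=-\beta$ and $\mathcal M_{21}=A\beta$, and the other off-diagonal entries are $O(\beta^2)$. For bounded $c$, therefore,
$$\det(\mathcal M-c)=(d_3-c)\big((d-c)^2+A\beta^2\big)+O(\beta^4).$$
Thus $\mathcal M$ has one real eigenvalue and a conjugate pair $c,\bar c$, where $c=d+i\sqrt A\,\beta(1+o(1))$.

The first and third rows of $\mathcal Mv=cv$ show that the eigenvector can be normalized by $v_2=1$, and that
$$v_1\to i/\sqrt{A_*},\qquad e^{5D}v_3\to-3/(8d_*).$$
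Consequently
$$\sum\omega_iv_i^2\to2,\qquad\sum\omega_iv_ie^{5\tau_i/2}\to1-\frac{3(A_*-1)}{8d_*}>0,\qquad\Big|\sum\omega_iv_ie^{-5\tau_i/2}\Big|\to\infty. \tag{4}$$

Since $f$ has one sign on each ring, $H_j$ is self-adjoint on $\mathcal X$ except for the interactions between different rings. By (2), for $\varepsilon\le\frac12$ these have norm at most $6e^{-(|j|+1/2)(D-1)}$. For $|j|\ge4$ the growth rate of $e^{-ijtH_j}$ is therefore at most $Ce^{-9D/2}$, which is $o(\beta)$.

Fix $D$ so large that the three sums in (4) are nonzero and
$$\|e^{-ijtH_j}\|\le e^{t\operatorname{Im}c/4}\qquad(|j|\ge4,\ t\ge0). \tag{5}$$

**Step 3: thin rings.** The substitutions $\tau=\tau_i+\varepsilon s$ identify $\mathcal X$ with the fixed space $\bigoplus_iL^2(|\omega_i|\chi\,ds)$. By (3), $\|H_2-H^0\|\to0$ as $\varepsilon\to0$, where
$$(H^0\xi)_i(s)=d_i\xi_i(s)+\sum_{l\ne i}\mathcal M_{il}\int\xi_l\chi+\omega_i\int\Phi_2(\varepsilon(s-s'))\big(\xi_i(s)-\xi_i(s')\big)\chi(s')\,ds' .$$

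On triples of constants, $H^0$ acts as $\mathcal M$. It preserves their orthogonal complement, the mean-zero triples, and is self-adjoint there. Change the inner product on the constants so that the eigenvectors of $\mathcal M$ are orthonormal; this change does not depend on $\varepsilon$. Now $H^0$ is normal, its spectrum lies in $\mathbb R\cup\{c,\bar c\}$, and $c$ is simple with orthogonal projector $P^0$.

The resolvent of $H^0$ is bounded, uniformly in $\varepsilon$, on a small circle around $c$. Hence $H_2$ has a rank-one Riesz projector $P=P^0+o(1)$, with eigenvalue $c_\varepsilon\to c$ and eigenvector $\xi_*=Pv\to v$. For $\xi\in\ker P$,
$$\operatorname{Im}(H_2\xi,\xi)\le\operatorname{Im}c\,\|P^0\xi\|^2+o(1)\|\xi\|^2=o(1)\|\xi\|^2.$$
Set $\lambda=-2ic_\varepsilon$. We can now fix $\varepsilon$ so small that $\operatorname{Re}\lambda\ge\operatorname{Im}c$, that
$$\|e^{-2itH_2}|_{\ker P}\|\le Ce^{t\operatorname{Im}c/4}\qquad(t\ge0), \tag{6}$$
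and, by (4), that $\int f\xi_*^2$ and $\int f\xi_*e^{\pm5\tau/2}$ are nonzero. Normalize $\xi_*$ by $2\pi\int f\xi_*^2=1$. The symmetry of $H_2$ gives $P\xi=2\pi\big(\int f\xi_*\xi\big)\xi_*$.

**Step 4: conclusion.** Extend $\xi_*$ to $\mathbb R$ by $\xi_*=\Phi_2*(f\xi_*)/(\Omega-c_\varepsilon)$, and put
$$h=r^{-1/2}\xi_*e^{-2i\phi},\qquad W=b\,r^{-1/2}\xi_*e^{2i\phi}.$$
The operator $G$ maps mean-zero $H^m$ functions with fixed compact support boundedly into $H^{m+1}$. So the identity $(\Omega-c_\varepsilon)h=G(bh)$ shows that $h\in H^m$ for all $m$. The numbers $\pi_0$ and $\pi_1$ equal $2\pi\int f\xi_*e^{\pm5\tau/2}$. This proves (V2).

Let $\tilde\psi(t)$ be the function inside the norm in (V3). It solves $\partial_t\tilde\psi=\mathcal L\tilde\psi$ and contains only even modes. Its mode $0$ is constant in time. Its mode $j=2$, and the conjugate of its mode $j=-2$, lie in $\ker P$. By (5), (6) and Parseval's identity,
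$$\|b\,\partial_\phi^k\tilde\psi(t)\|_2\le C_{k,\psi}\,e^{t\operatorname{Re}\lambda/4}\qquad\text{for every }k.$$
Duhamel's formula along the transport gives
$$\|\partial_\phi^k\tilde\psi(t)\|_{H^{m+1}}\le C(1+t)^{m+1}\Big(1+\int_0^t\|b\,\partial_\phi^{k+1}\tilde\psi\|_{H^m}\,dt'\Big).$$
Four iterations yield $\|\tilde\psi(t)\|_{H^4}\le C_\psi e^{t\operatorname{Re}\lambda/2}$.

Finally, multiplying $\Theta$ by a positive constant gives $\operatorname{Re}\lambda=1$. A dilation $\Theta\mapsto a\Theta(\cdot/a)$, which preserves $\lambda$, places the support of $\nabla\Theta$ in $\{r\ge2\}$. ∎

From now on $\Theta$ is fixed, and $C$ denotes constants depending only on the objects in Proposition 4.

## 4. Nested vortices

Let $0<\eta\le\frac12$ and let $\kappa_*$ be small. Consider any sequence with
$$0<\kappa_k\le\kappa_*,\qquad\kappa_{k-1}^2\le\kappa_k. \tag{7}$$
Define
$$\sigma_k=(1+\eta)^k,\qquad\ell_0=1,\qquad\ell_{k+1}=\kappa_k\ell_k,\qquad m_k=\sigma_k\ell_k^5 .$$
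Our datum will be
$$\theta_0=\sum_{k\ge0}\sigma_k\ell_k\,\Theta(\cdot/\ell_k). \tag{8}$$
We call the $k$-th term *level $k$*. It has size $\ell_k$ and growth rate $\sigma_k$, and its second moments scale like $m_k$.

### Approximate solutions

Fix $N$ and a small $\delta>0$, and take $\kappa_*$ so small that $2\kappa_*^5\le\delta$. Until Section 6, levels range over $0\le k\le N$. Put
$$w_k(0)=0\quad(k<N),\qquad w_N(0)=\frac{2m_{N+1}}{\delta m_N}\operatorname{Re}W .$$
Let $\theta^N$ solve
$$\partial_t\theta^N+U\theta^N\cdot\nabla\theta^N=\nu\Delta\theta^N,\qquad\nu=\ell_{N+1}^6,$$
with datum $\sum_{k\le N}\sigma_k\ell_k(\Theta+w_k(0))(\cdot/\ell_k)$. This subcritical equation has a unique global solution, continuous in time with values in every $H^m$ [8, 18]. It is even by uniqueness.

Evolve each summand of the datum by the *linear* advection–diffusion equation with drift $U\theta^N$ and viscosity $\nu$. This defines functions $w_k$ with
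$$\theta^N(t,x)=\sum_{k\le N}\sigma_k\ell_k\,(\Theta+w_k(t))(x/\ell_k).$$
Each $w_k(t)$ is a real, even Schwartz function with mean zero. By the maximum principle,
$$\|w_k(t)\|_{L^1\cap L^\infty}\le C. \tag{9}$$

Seen from level $k$, the other levels contribute
$$w_k^{\rm in}=\sum_{l>k}\frac{\sigma_l\ell_l}{\sigma_k\ell_k}w_l\Big(\frac{\ell_k\,\cdot}{\ell_l}\Big),\qquad w_k^{\rm out}=\sum_{l<k}\frac{\sigma_l\ell_l}{\sigma_k\ell_k}w_l\Big(\frac{\ell_k\,\cdot}{\ell_l}\Big),\qquad\Omega_k=\sum_{l\ne k}\frac{\sigma_l}{\sigma_k}\Omega\Big(\frac{\ell_k\,\cdot}{\ell_l}\Big).$$
With $v_k=U(w_k+w_k^{\rm in}+w_k^{\rm out})$ and $\nu_k=\nu/(\sigma_k\ell_k^2)\le1$, we have
$$\sigma_k^{-1}\partial_tw_k+(\Omega+\Omega_k)\partial_\phi w_k+v_k\cdot\nabla(\Theta+w_k)=\nu_k\Delta(\Theta+w_k). \tag{10}$$
By (V1), $|\Omega(r)|\le C\min(r,1/r)$. Together with (7) and (9), this gives
$$r|\Omega_k(r)|\le C\kappa_k^{1/2}(1+r^2),\qquad\|w_k^{\rm in}\|_{L^1\cap L^\infty}\le C\kappa_k. \tag{11}$$

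### Quantities to be estimated

Let $\rho=(|x|-R)_+$. We measure the size of $w_k$ by
$$y_k=\|w_k\|_2,\qquad T_k=\int\rho^7w_k^2,\qquad z_k=y_k+T_k^{1/2}.$$
Thus $z_k$ is comparable to $\|(1+r)^{7/2}w_k\|_2$, and $\int(1+r^2)|w_k|\le Cz_k$. The unstable amplitude and the quadrupole moment are
$$a_k=\langle w_k,h\rangle,\qquad Q_k=\langle w_k,r^2e^{-2i\phi}\rangle.$$
The influence of the inner and the outer levels is measured by
$$F_k=\sum_{l>k}\frac{m_l}{m_k}z_l,\qquad B_k=\nu_k+\sum_{l<k}\Big(\frac{\ell_l}{\ell_k}\Big)^{19/4}y_l .$$

**Lemma 5.** *With $\zeta=3i\pi_1/(8\pi)\ne0$,*
$$\|w_k^{\rm out}\|_2+\|w_k^{\rm out}\|_7^{7/2}\le CB_k, \tag{12}$$
$$\|Uw_k^{\rm in}\|_{L^2(r\ge2)}+\|Uw_k^{\rm in}\|_{L^7(r\ge2)}^{7/2}\le C\min(1,F_k), \tag{13}$$
$$\Big|\langle Uw_k^{\rm in}\cdot\nabla\Theta,h\rangle+\zeta\sum_{l>k}\frac{m_l}{m_k}Q_l\Big|\le C\kappa_k^{1/2}F_k. \tag{14}$$

*Proof.* The $l$-th term of $w_k^{\rm out}$ has $L^2$ norm at most $(\ell_l/\ell_k)^2y_l$. By (9), its $L^7$ norm is at most
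$$C(\ell_l/\ell_k)^{9/7}y_l^{2/7}\le C(\ell_k/\ell_l)^{1/14}B_k^{2/7}.$$
Summing over $l$ gives (12).

Let $g=w_k^{\rm in}$. By scaling,
$$\int r^2|g|\le CF_k,\qquad\|r^{7/2}g\|_2\le C\kappa_k^{1/2}F_k .$$
Write $g=g_0+g_1$ with $g_0=g\mathbf 1_{r\le1}$. By Cauchy–Schwarz,
$$\|g_1\|_2+\int r^2|g_1|+\int r^3|g_0|\le C\kappa_k^{1/2}F_k. \tag{15}$$
We have $\int g_0=-\int g_1$, and the first moments of $g_0$ vanish by evenness. Taylor expansion of the kernel therefore gives $|Ug_0|\le CF_kr^{-2}$ for $r\ge2$. Also $\|Ug_1\|_7^{7/2}\le C\|g_1\|_2$, because $g_1$ is bounded. This proves (13) when $F_k\le1$. When $F_k>1$, it follows from (11).

The quadratic term in the expansion of $|x-x'|^{-1}$ in $x'$ is $r'^2r^{-3}\big(\frac14+\frac34\cos2(\phi-\phi')\big)$. Put
$$Q=\langle g,r^2e^{-2i\phi}\rangle=\sum_{l>k}\frac{m_l}{m_k}Q_l.$$
By (15), in $C^1(\{2\le r\le R\})$,
$$Gg_0=\text{(a radial function)}+\frac3{16\pi r^3}\big(Qe^{2i\phi}+\bar Qe^{-2i\phi}\big)+O(\kappa_k^{1/2}F_k).$$
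Insert this into $\langle Ug_0\cdot\nabla\Theta,h\rangle=-\langle\partial_\phi Gg_0,bh\rangle$, and bound the contribution of $g_1$ by (15). This gives (14). ∎

**Lemma 6.** *Fix $t_0\ge0$. For $t\ge t_0$ put*
$$S_k=z_k^2+\kappa_k^{1/2}z_k+F_k+B_k,\qquad J_k(t)=e^{\sigma_k(t-t_0)/2}z_k(t_0)+\sigma_k\int_{t_0}^te^{\sigma_k(t-t')}S_k(t')\,dt'.$$
*Then, for every even $\psi\in C_c^\infty$ and every $0<\gamma\le1$,*
$$\Big|\sigma_k^{-1}\dot a_k-\lambda a_k-\zeta\sum_{l>k}\frac{m_l}{m_k}Q_l\Big|\le C\big(z_k^2+\kappa_k^{1/2}(z_k+F_k)+B_k\big), \tag{16}$$
$$\big|\big\langle w_k(t)-2\operatorname{Re}\big(e^{\lambda\sigma_k(t-t_0)}a_k(t_0)W\big),\psi\big\rangle\big|\le C_\psi J_k(t), \tag{17}$$
$$y_k(t)\le Ce^{\sigma_k(t-t_0)}|a_k(t_0)|+CJ_k(t), \tag{18}$$
$$\sigma_k^{-1}\dot T_k\le\gamma T_k+C\gamma^{-6}\big(y_k+\min(1,F_k)+B_k\big)^2. \tag{19}$$

*Proof.* Testing (10) with any $\psi\in H^4$ gives
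$$\sigma_k^{-1}\langle\partial_tw_k,\psi\rangle=\langle w_k,\mathcal L\psi\rangle-\langle Uw_k^{\rm in}\cdot\nabla\Theta,\psi\rangle+\mathcal R,$$
where
$$\mathcal R=-\langle Uw_k^{\rm out}\cdot\nabla\Theta,\psi\rangle+\langle w_k,\Omega_k\partial_\phi\psi+v_k\cdot\nabla\psi\rangle+\nu_k\langle\Theta+w_k,\Delta\psi\rangle .$$
By (9), (11) and (12),
$$|\mathcal R|\le C\|\psi\|_{H^4}\big(z_k^2+\kappa_k^{1/2}z_k+B_k\big).$$
Taking $\psi=h$ and using (14) gives (16). To obtain (17), use the test function $e^{\sigma_k(t-t')\mathcal L}\psi$ at time $t'$, integrate over $[t_0,t]$, and apply (13) and (V3).

For (18), approximate the compact operator $\mathcal C_\Theta$ of Lemma 3, within $\frac14$ in norm, by a finite-rank operator built from test functions. This gives fixed $\psi_1,\dots,\psi_q\in C_c^\infty$ with
$$|\langle w_k,Uw_k\cdot\nabla\Theta\rangle|\le\tfrac14y_k^2+y_k\sum_j|\langle w_k,\psi_j\rangle|.$$
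We may take the $\psi_j$ even, because $w_k$ is even. In the $L^2$ estimate for (10) the transport terms cancel, and we get
$$\sigma_k^{-1}\dot y_k\le\tfrac14y_k+\sum_j|\langle w_k,\psi_j\rangle|+C(F_k+B_k).$$
Insert (17) and integrate, using $J_k(t')\le e^{-\sigma_k(t-t')/2}J_k(t)$ for $t'\le t$. This proves (18).

For (19), multiply (10) by $2\rho^7w_k$. The weight is radial, $\Theta$ vanishes on its support, and $\Delta\rho^7\le49\rho^5$. By Young's inequality and (9),
$$\sigma_k^{-1}\dot T_k\le\int w_k^2\big(7\rho^6|v_k|+49\rho^5\big)\le\gamma T_k+C\gamma^{-6}\Big(y_k^2+\int_{r\ge R}|v_k|^7\Big).$$
Now use $\|Uw_k\|_7^7\le Cy_k^2$, (12) and (13). ∎

Estimate (19) requires no smallness. It is our substitute for finite speed of propagation.

## 5. Passing the instability to the next level

Put $Z_k=m_kz_k$ and $K=\eta^{-2}$. We say that level $n$ is *ready* at a given time if, with $\alpha=m_n|a_n|$,
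$$m_{n+1}+\sum_{k>n}Z_k\le\delta\alpha,\qquad\alpha\le Km_{n+1},\qquad Z_k\le K^{n-k+1}\alpha\quad(k\le n). \tag{20}$$
At time $0$ we have $m_Na_N=m_{N+1}/\delta$ and $z_N\le Ca_N$. So level $N$ is ready at time $0$ if $\eta$ is small in terms of $\delta$.

**Proposition 7.** *There are $\delta,\eta,\kappa_*>0$, independent of $N$ and of the sequence in (7), such that the following holds. If level $n\le N$ is ready at time $t_0$, then at some time*
$$t_1\in\big(t_0,\ t_0+5\sigma_n^{-1}\log(1/\kappa_n)\big]$$
*we have*
$$|\langle\theta^N(t_1),h(\cdot/\ell_n)\rangle|\ge\tfrac12\delta\sigma_n\ell_n^3, \tag{21}$$
*and, if $n\ge1$, level $n-1$ is ready at time $t_1$.*

*Proof.* We choose constants in the order $M,R',\delta,\eta,\kappa_*$. The first two are large. The last three are small, and in particular $M^2\delta\le1$ and $M\eta\le1$. Constants $C$ depend on none of them. We write $o(1)$ for a quantity that tends to $0$ as $\kappa_*\to0$ with the first four constants fixed, uniformly in $N,n,k,t$ and in the sequence (7).

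Shift the indices and rescale so that $n=0$, $t_0=0$ and $\sigma_0=\ell_0=m_0=1$. Outer levels now have negative indices, and (20) keeps its form. Write $\kappa=\kappa_0$ and $\alpha=|a_0(0)|$. By (20),
$$\kappa^5\le\alpha\le2K\kappa^5.$$
Before rescaling we had $m_k\nu_k\le\nu\le\kappa_nm_{n+1}$. So now $m_k\nu_k\le\kappa\alpha$ for every $k$.

Define
$$t_1=\log(\delta/\alpha),\qquad E(t)=\alpha\big(e^t+Ke^{(1-\eta/4)t}\big).$$
Then $t_1\le5\log(1/\kappa)$ and $e^{-\eta t_1}=o(1)$. For $0\le t'\le t\le t_1$ we therefore have
$$E(t')\le e^{-(1-\eta/4)(t-t')}E(t),\qquad E(t)\le\min(2\delta,\,2K\alpha e^t),\qquad\int_0^{t_1}e^{-t}E^2\,dt\le3\delta\alpha. \tag{22}$$

We claim that on $[0,t_1]$
$$Z_k(t)\le MK^{|k|}E(t)\qquad\text{for all }k\le0. \tag{23}$$
By (20), this holds at $t=0$ with $M$ replaced by $1$. In Steps 1–4 we assume (23) on an initial subinterval of $[0,t_1]$ and improve it there.

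**Step 1: the influence of outer levels.** By definition,
$$m_kB_k=m_k\nu_k+\sum_{l<k}\frac{\sigma_k}{\sigma_l}\Big(\frac{\ell_k}{\ell_l}\Big)^{1/4}m_ly_l .$$
For $k\le0$, (23) and (7) bound the sum by $4MK\kappa_k^{1/8}K^{|k|}E$. Hence
$$m_kB_k\le o(1)K^{|k|}E\quad(k\le0),\qquad B_0\le5MK\kappa^{1/8}E. \tag{24}$$
For $k\ge1$, use $\nu_k\le1$, the bound $y_l\le C$ for $l\ge1$, and (23) for $l\le0$. Summing geometric series, we find constants $c_k,c_k'$ with
$$\sigma_k^{7/2}m_k(1+B_k)\le c_k+c_k'E,\qquad\sum_{k\ge1}c_k\le Cm_1,\qquad\sum_{k\ge1}c_k'\le CM\kappa^{1/4}. \tag{25}$$

**Step 2: the inner levels.** For $k\ge1$, apply (19) with $\gamma=1/\sigma_k$:
$$\dot T_k\le T_k+C\sigma_k^7(1+B_k)^2 .$$
Together with $y_k\le C$, (22) and (25), this gives
$$Z_k(t)\le Ce^{t/2}\big(Z_k(0)+m_k+c_k\big)+Cc_k'E(t).$$
Summing over $k\ge1$ and using (20),
$$F_0(t)=\sum_{k\ge1}Z_k(t)\le C\delta\alpha e^{t/2}+CM\kappa^{1/4}E(t)\le CE(t). \tag{26}$$

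**Step 3: level $0$.** By (23), (24) and (26),
$$S_0\le M^2E^2+C\delta\alpha e^{t/2}+CMK\kappa^{1/8}E.$$
Since $\kappa^{1/8}t_1=o(1)$, (22) gives $\int_0^te^{-t'}S_0\,dt'\le CM^2\delta\alpha$. Also (16) implies $|\dot a_0-\lambda a_0|\le CS_0$. Therefore
$$J_0(t)\le K\alpha e^{t/2}+CM^2\delta\,\alpha e^t,\qquad|a_0(t)-e^{\lambda t}a_0(0)|\le CM^2\delta\,\alpha e^t. \tag{27}$$
By (18) and $M^2\delta\le1$, we get $y_0\le CE$.

**Step 4: the outer levels, and the proof of (23).** Let $k\le-1$. Since $m_k^{-1}\le(2\kappa_*^5)^{|k|}$, (23) gives $z_k=o(1)$. By (23) and (26), $m_kF_k\le CMK^{|k|-1}E$. With (24), it follows that
$$m_kS_k\le CMK^{|k|-1}E.$$
Moreover $\sigma_k\le1-\eta/2$. So (18), (20) and (22) give
$$m_ky_k\le CK^{|k|+1}\alpha e^{\sigma_kt}+C\eta^{-1}MK^{|k|-1}E\le C(1+M\eta)K^{|k|}E.$$

We now know that $m_k(y_k+F_k+B_k)\le CK^{|k|}E$ for every $k\le0$. Apply (19) with $\gamma=1$, recalling that $\sigma_k\le1$. With (22), this yields
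$$Z_k\le C_1K^{|k|}E\qquad(k\le0),$$
where $C_1\ge1$ does not depend on $M$. Fix $M=2C_1$. There are only finitely many levels, so by continuity (23) holds on all of $[0,t_1]$, and so do the estimates above.

**Step 5: the signal at level $0$.** Radial functions pair to zero with $h$. By (11), (12) and (24),
$$\langle\theta^N(t_1),h\rangle=a_0(t_1)+\langle w_0^{\rm in}+w_0^{\rm out},h\rangle=a_0(t_1)+o(1).$$
By (27), $|a_0(t_1)|\ge\frac34\delta$ if $\delta$ is small. This proves (21).

**Step 6: resonant transfer to level $-1$.** Let $\psi$ be $r^2e^{-2i\phi}$ times a smooth radial cutoff, with values in $[0,1]$ and equal to $1$ for $r\le R'$, where $R'\ge R$. Then
$$\langle W,\psi\rangle=\pi_0,\qquad\langle\overline W,\psi\rangle=0,\qquad|Q_0-\langle w_0,\psi\rangle|\le CR'^{-1/2}z_0.$$
By (17) and (23),
$$|Q_0(t)-\pi_0e^{\lambda t}a_0(0)|\le CMR'^{-1/2}E(t)+C_{R'}J_0(t).$$

Put $\mathcal A=m_{-1}a_{-1}$ and $\sigma=\sigma_{-1}=1/(1+\eta)$. Multiply (16), for $k=-1$, by $m_{-1}$. By Step 4 and (24), the right side becomes $o(1)E$. The terms with $l\ge1$ on the left are $O(F_0)$. Using (26) and (27), we obtain
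$$\sigma^{-1}\dot{\mathcal A}=\lambda\mathcal A+\zeta\pi_0a_0(0)e^{\lambda t}+\mathcal E,\qquad|\mathcal E|\le(\epsilon+o(1))\,\alpha e^t+C'\alpha e^{(1-\eta/4)t}.$$
Here $C'$ depends only on $M,R',\delta,\eta$, and
$$\epsilon=CMR'^{-1/2}+C_{R'}M^2\delta$$
does not depend on $\eta$. Put $c_*=|\zeta\pi_0|/(2|\lambda|)$, which is positive by (V2). Choose $R'$, and then $\delta$, so that $\epsilon\le c_*/2$.

Since $\sigma/(1-\sigma)=1/\eta$, integration gives
$$\mathcal A(t_1)=e^{\sigma\lambda t_1}\mathcal A(0)+\frac{\zeta\pi_0a_0(0)}{\eta\lambda}\big(e^{\lambda t_1}-e^{\sigma\lambda t_1}\big)+\sigma\int_0^{t_1}e^{\sigma\lambda(t_1-t)}\mathcal E(t)\,dt .$$
We have $|\mathcal A(0)|\le CK^2\alpha$ and $\alpha e^{t_1}=\delta$, so the two terms containing $e^{\sigma\lambda t_1}$ are $o(1)$. The integral term has modulus at most $\epsilon\delta/\eta+o(1)$. Hence
$$c_*\delta/\eta\le|\mathcal A(t_1)|\le3c_*\delta/\eta. \tag{28}$$

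It remains to check (20) for level $-1$ at time $t_1$, with $|\mathcal A(t_1)|$ in place of $\alpha$. By (22), (23) and (26), at that time
$$m_0+\sum_{k\ge0}Z_k\le C,\qquad Z_k\le2M\delta K^{|k|}\quad(k\le-1).$$
By (28), the three conditions in (20) hold as soon as
$$C\le c_*\delta^2/\eta,\qquad3c_*\delta/\eta\le\eta^{-2},\qquad2M\le c_*/\eta .$$
We choose $\eta$ small enough for these, and finally choose $\kappa_*$. ∎

## 6. Proof of Theorem 1

Fix $\delta,\eta,\kappa_*$ as in Proposition 7.

**Choice of scales.** Let $q_n=\inf\{p\ge2:\Gamma(p)\ge\sigma_n\}$. These numbers are finite and nondecreasing, and they tend to infinity. Moreover
$$\sum_n\frac{q_n-2}{\sigma_n}=\int_2^\infty\sum_{n:\,\sigma_n>\Gamma(p)}\sigma_n^{-1}\,dp\le C_\eta\int_2^\infty\frac{dp}{\Gamma(p)}<\infty .$$
Define $\kappa_k$ by
$$\log(1/\kappa_k)=\log(1/\kappa_*)+\sum_{j\ge0}2^{-j}q_{k+1+j}.$$
Since $1+\eta<2$, the series converges, (7) holds, and
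$$\mathcal T_n:=5\sum_{k\ge n}\sigma_k^{-1}\log(1/\kappa_k)$$
is finite. In particular $\mathcal T_n\to0$.

**The datum.** Define $\theta_0$ by (8). It is radial, compactly supported and smooth away from $0$. Since $\log(1/\ell_n)\ge q_1+\dots+q_n$, the series $\sum\sigma_n\ell_n^{2-s}$ converges for every $s<2$. So $\theta_0\in H^s$ for all such $s$.

Given $p\ge2$, let $j\ge1$ be the least index with $q_j\ge p$. Then $\sigma_{j-1}\le\Gamma(p)$, and
$$\|\nabla\theta_0\|_p\le C\sum_n\sigma_n\ell_n^{2/p}\le C\sum_{n<j}\sigma_n+C\sum_{n\ge j}\sigma_ne^{-2(n-j+1)}\le C_\eta\Gamma(p).$$
The symmetry $\theta\mapsto c\,\theta(ct,x)$ removes the constant $C_\eta$, so it suffices to prove non-uniqueness for this datum. The same series shows that $\theta^N(0)\to\theta_0$ in $W^{1,p}$ for every $p<\infty$, and hence in $L^1\cap L^\infty$.

**The cascade.** Level $N$ of $\theta^N$ is ready at time $0$. Apply Proposition 7 for $n=N,N-1,\dots,0$. We obtain times $t_n^N\le\mathcal T_n$ with
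$$|\langle\theta^N(t_n^N),h(\cdot/\ell_n)\rangle|\ge\tfrac12\delta\sigma_n\ell_n^3. \tag{29}$$

**The limit.** We have $\|\theta^N(t)\|_p\le\|\theta^N(0)\|_p$ for all $p$, and $\partial_t\theta^N$ is bounded in $L^\infty_tH^{-2}_x$. By the Arzelà–Ascoli theorem, a subsequence converges to some $\theta$ weakly in $L^2$, locally uniformly in time. By a diagonal argument we may also assume that $t_n^N\to t_n\le\mathcal T_n$ for every $n$.

The nonlinear term passes to the limit by Lemma 3, and the viscous term tends to zero. The $L^p$ inequalities survive by lower semicontinuity. Thus $\theta$ is an admissible solution with datum $\theta_0$. It conserves the Hamiltonian by Section 2.

Passing to the limit in (29) gives
$$\langle\theta(t_n),h(\cdot/\ell_n)\rangle\ne0\qquad\text{for every }n.$$
This pairing vanishes on radial functions. Hence $\theta(t_n)$ is not radial, $t_n>0$, and $t_n\to0$.

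Rotating $\theta$ through an angle $\vartheta$ preserves the equation and the datum, and multiplies the pairing by $e^{-2i\vartheta}$. The rotations with $0\le\vartheta<\pi$ are therefore pairwise distinct admissible solutions with all the stated properties. None of them is the stationary solution. ∎
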